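\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bd}{\mathbf d}
\newcommand{\cH}{\mathcal H}
\newcommand{\oH}{\overline{\mathcal H}}
\newcommand{\cO}{\mathcal O}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Sad}{\operatorname{Sad}}

\title[Multiplier rigidity in the plane]{Multiplier rigidity for polynomial automorphisms of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

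\begin{abstract}
The \emph{trace spectrum} of a polynomial automorphism $f$ of $\C^2$ lists, for every $n$, the traces of $Df^n$ at the fixed points of $f^n$. We prove that this spectrum determines an automorphism of dynamical degree greater than one up to finitely many conjugacy classes, and that it determines a generic automorphism of any multidegree up to conjugacy. We also show that stable algebraic families of such automorphisms are trivial.
\end{abstract}
\maketitle

\section{Introduction}

Let $p_0,\dots,p_{k-1}$ be monic centered polynomials of degrees $d_i\ge2$, and consider the map
\begin{equation}\label{normal_form}
f=h_{k-1}\circ\dots\circ h_0,\qquad h_i(x,y)=(p_i(x)+a_iy,\,x),\quad a_i\in\C^*.
\end{equation}
Its \emph{multidegree} is $\bd=(d_0,\dots,d_{k-1})$, and its dynamical degree is $d=d_0\cdots d_{k-1}$. A polynomial automorphism of $\C^2$ of dynamical degree greater than one is called \emph{loxodromic}. By a theorem of Friedland and Milnor~\cite{FM}, it is polynomially conjugate to a map of the form~\eqref{normal_form}.

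We call two loxodromic automorphisms \emph{isospectral} if, for every $n$, the differentials of their $n$-th iterates have the same unordered list of traces at the fixed points, counted with multiplicities. This holds in particular when the two maps have the same multipliers.

In one variable, McMullen~\cite{Mc} proved that the multipliers determine a rational map up to finitely many conjugacy classes, apart from the flexible Latt\`es maps. The corresponding problem in the plane goes back to~\cite{FM}. We show that there are no exceptions in this setting.

\begin{thmx}\label{thmA}
The loxodromic automorphisms that are isospectral to a given one form finitely many conjugacy classes.
\end{thmx}

In fact, any positive proportion of the traces, or of the unstable multipliers, is enough (see Theorem~\ref{proportion_theorem}).

For a generic rational map there is only one conjugacy class, as was shown by Ji and Xie~\cite{JX}. Huguin~\cite{Hu} proved that for generic polynomials the periods $1$ and $2$ suffice. Our second theorem gives generic uniqueness in the plane.

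\begin{thmx}\label{thmB}
For every multidegree $\bd$ there is a nonempty Zariski open set of maps $f$ of the form~\eqref{normal_form} such that every loxodromic automorphism isospectral to $f$ is polynomially conjugate to $f$.
\end{thmx}

Neither the Jacobian nor the multidegree of the second map is prescribed. Genericity cannot be omitted. A map $f$ of Jacobian $1$ is isospectral to $f^{-1}$, and for $\bd=(2,3,4)$ these maps are not conjugate, because the multidegree is a conjugacy invariant up to cyclic permutation~\cite{FM}.

The closest earlier work is that of Cantat and Dujardin~\cite{CD}. They proved finiteness and generic uniqueness for single H\'enon maps ($k=1$). For $k\ge2$ they proved finiteness, and triviality of stable algebraic families, when \emph{every} coefficient $a_i$ is prescribed. They left open whether this assumption can be dropped, the obstacle being the growth of the Lyapunov exponent when the $a_i$ degenerate. They also posed the uniqueness problem for general loxodromic automorphisms. Theorems~\ref{thmA} and~\ref{thmB}, with Corollary~\ref{stable_corollary} and Theorem~\ref{growth_theorem} below, answer these questions.

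One ingredient, averaging over periodic orbits, is related to the work of Firsova and Gorbovickis~\cite{FG} on critical points of multipliers. They label periodic orbits by itineraries, so that logarithms of multipliers become Birkhoff sums, and then average over all itineraries. In particular, the degree $n$ roots of most multipliers of period $n$ are governed by the Lyapunov exponent. Such averages do not depend on the labelling, so they can be read from an unordered spectrum. We use similar averages twice. The roots of the multipliers give the Lyapunov exponent, which will bound the coefficients of $f$. Near the degenerate map with $p_i=x^{d_i}$ and $a_i=0$, the derivatives of the multipliers in the parameters are Birkhoff sums, and their moments will recover $\bd$ and the individual coefficients.

Several other ingredients have precedents. The reduction of finiteness to growth of the Lyapunov exponent is the scheme of~\cite{CD}. Estimates of this exponent through critical points appear in~\cite{BS5,Du,CD}. Derivatives of multipliers at $z^d$ were computed by Gorbovickis~\cite{Go}, and Huguin~\cite{Hu} combined them with a properness theorem to get generic uniqueness in one variable. The new steps are the rescaling argument of Section~\ref{growth_sec} and the arithmetic study of Birkhoff sums in Section~\ref{averaging_sec}.

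Section~\ref{statement_sec} fixes the notation and gives the sharper statements. Section~\ref{algebraic_sec} treats the traces as roots of polynomial equations. In Section~\ref{proofs_sec} we deduce the main results from three auxiliary statements. Two of them are proved in Section~\ref{averaging_sec} and the third in Section~\ref{growth_sec}.

\section{Statement of results}\label{statement_sec}

Write $p_i(x)=x^{d_i}+\sum_{j=2}^{d_i}c_{i,j}x^{d_i-j}$. If we allow $a_i=0$, the maps~\eqref{normal_form} of multidegree $\bd$ form a vector space $\oH_\bd$ of dimension $N=d_0+\dots+d_{k-1}$, with coordinates $c_{i,j}$ and $a_i$. Let $|f|$ be the largest modulus of these coordinates. The automorphisms form the Zariski open set $\cH_\bd$ on which $\Jac f=(-1)^ka_0\cdots a_{k-1}$ does not vanish.

We extend $d_i$, $p_i$ and $a_i$ to $k$-periodic sequences indexed by $\Z$. Then $f(x_0,x_{-1})=(x_k,x_{k-1})$, where
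\begin{equation}\label{recurrence}
x_{i+1}=p_i(x_i)+a_ix_{i-1}.
\end{equation}
Define $D_i\in\Z[1/d]$ for $i\in\Z$ by $D_0=1$ and $D_{i+1}=d_iD_i$. Thus $D_{i+k}=dD_i$. If $\zeta$ is a root of unity of order prime to $d$, then $\zeta^m$ is well defined for all $m\in\Z[1/d]$.

Let $f\in\cH_\bd$. We write $\Sad_n$ for the set of saddle fixed points of $f^n$. For $z\in\Sad_n$, the \emph{unstable multiplier} $\rho_n(z)$ is the eigenvalue of $Df^n(z)$ of modulus greater than one. We rely on the following known facts.

\begin{enumerate}
\item[(F1)] \cite{BS1} The functions $d^{-n}\log^+\|f^{\pm n}\|$ converge locally uniformly to functions $G^\pm$. Put $T^\pm=dd^cG^\pm$. If $L$ is a horizontal line, then $d^{-n}[f^n(L)]\to T^-$. The product $\mu=T^+\wedge T^-$ is an invariant probability measure, supported on the compact set of points with bounded full orbit.
\item[(F2)] \cite{BS3} The measure $\mu$ is ergodic, and its Lyapunov exponent
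$$\chi(f)=\inf_{l\ge1}\frac1l\int\log\|Df^l\|\,d\mu$$
is at least $\log d$. Applying this to $f^{-1}$ as well, we have
$$\chi(f)\ge\log d+\log^+|\Jac f|.$$
\item[(F3)] \cite{BLS} As $n\to\infty$,
$$d^{-n}\sum_{z\in\Sad_n}\delta_z\to\mu,\qquad d^{-n}\sum_{z\in\Sad_n}\frac1n\log|\rho_n(z)|\to\chi(f).$$
\end{enumerate}

Theorem~\ref{thmA} is a special case of the next result, in which inclusions take multiplicities into account.

\begin{theorem}\label{proportion_theorem}
Let $d\ge2$, and let $U_1,U_2,\dots$ be finite multisets of complex numbers with $\limsup d^{-n}\#U_n>0$. Each of the following conditions is satisfied by only finitely many conjugacy classes of automorphisms $f$ of dynamical degree $d$:
\begin{enumerate}
\item[(a)] for every $n$, the list of traces of $Df^n$ at the fixed points of $f^n$ contains $U_n$;
\item[(b)] for every $n$, the list of unstable multipliers $\rho_n(z)$, $z\in\Sad_n$, contains $U_n$.
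\end{enumerate}
\end{theorem}

An \emph{algebraic family} is a morphism $\lambda\mapsto f_\lambda$ from an irreducible quasi-projective variety $\Lambda$ to $\cH_\bd$. As in~\cite{CD}, we call it \emph{stable} if for some $\lambda_0\in\Lambda$ there are sets $A_n$ of saddle fixed points of $f_{\lambda_0}^n$, with $\limsup d^{-n}\#A_n>0$, whose points can be continued as saddles along every path in $\Lambda$.

\begin{corollary}\label{stable_corollary}
Every stable algebraic family is constant.
\end{corollary}

All our results depend on the following estimate, which places no restriction on the coefficients $a_i$.

\begin{theorem}\label{growth_theorem}
There is a constant $C=C(\bd)$ such that for all $f\in\cH_\bd$,
$$
\frac{d-1}{2kd^2}\log^+|f|-C\le\chi(f)\le N\log^+|f|+C.
$$
\end{theorem}

\section{Traces of periodic orbits as algebraic functions}\label{algebraic_sec}

For $f\in\oH_\bd$, set
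$$
S_n(f,T)=\prod_{z\in\Fix(f^n)}\bigl(T-\tr Df^n(z)\bigr),
$$
where fixed points are repeated according to their multiplicities. Two maps are isospectral exactly when they have the same polynomials $S_n$.

\begin{lemma}\label{polynomial_lemma}
The function $S_n$ is a polynomial on $\oH_\bd\times\C$, monic of degree $d^n$ in $T$.
\end{lemma}
\begin{proof}
The fixed point scheme of $f^n$ is defined by the equations~\eqref{recurrence} with $i\in\Z/kn\Z$. Their leading monomials $x_i^{d_i}$ are pairwise coprime and have coefficient one. Hence the quotient algebra is a free module of rank $d^n$ over $\C[c_{i,j},a_i]$. The function $S_n$ is the characteristic polynomial of multiplication by $\tr Df^n$ on this module.
\end{proof}

\begin{definition}
A \emph{shift} replaces the sequence $(p_i,a_i)$ by $(p_{i+s},a_{i+s})$, for some $s\in\Z$. For $\xi^{d-1}=1$, the \emph{rotation} by $\xi$ is the substitution $x_i\mapsto\xi^{D_i}x_i$ in~\eqref{recurrence}. It acts on the coefficients by
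\begin{equation}\label{rotation}
c_{i,j}\mapsto\xi^{jD_i}c_{i,j},\qquad a_i\mapsto\xi^{D_{i+1}-D_{i-1}}a_i.
\end{equation}
A composition of shifts and rotations is called a \emph{standard isomorphism}.
\end{definition}

A standard isomorphism is linear and takes every automorphism to a conjugate one. By continuity, it preserves the polynomials $S_n$ on all of $\oH_\bd$.

The next lemma will be used both at the origin of $\oH_\bd$ and at infinity. Its proof is the usual argument with approximate roots of a polynomial. A polynomial is \emph{centered} if its roots sum to zero.

\begin{lemma}\label{one_root_lemma}
Let $P_0,\dots,P_{m-1}$ be monic centered polynomials of degrees at least $2$, where $m\ge1$. Let $b_i\in\C$ and $\gamma_i\in\C^*$. Define
$$
q_{-1}=0,\qquad q_0=z,\qquad q_{i+1}=\gamma_i\bigl(P_i(q_i)+b_iq_{i-1}\bigr).
$$
Then $q_m$ is centered. If $q_m$ has only one distinct root, then every $P_i$ is a monomial and $b_1=\dots=b_{m-1}=0$.
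\end{lemma}
\begin{proof}
Put $n_i=\deg P_i$ and $e_i=\deg q_i$. We have
$$
q_{i+1}=\gamma_i(q_i^{n_i}+R_i),\qquad R_i=\bigl(P_i(q_i)-q_i^{n_i}\bigr)+b_iq_{i-1},
$$
and $\deg R_i<(n_i-1)e_i$. By induction, every $q_i$ with $i\ge0$ is centered. So if $q_m$ has only one root, it is a monomial.

Suppose that $q_{i+1}$ is a monomial. If the second highest nonzero term of $q_i$ had degree $e\ge0$, then $q_i^{n_i}$ would have a nonzero term of degree $(n_i-1)e_i+e$, which $R_i$ cannot cancel. Hence $q_i$ is a monomial and $R_i=0$. The first summand of $R_i$ is then a polynomial in $z^{e_i}$, while $0<e_{i-1}<e_i$ for $i\ge1$. Therefore both summands vanish. Descending induction on $i$ finishes the proof.
\end{proof}

At the origin of $\oH_\bd$, the first coordinate of $f$ is $x^d$, and $f$ does not depend on $y$. Consequently,
$$
S_n(0,T)=T(T-d^n)^{d^n-1}.
$$
This expression depends on $\bd$ only through $d$.

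\begin{lemma}\label{origin_lemma}
If $g\in\oH_\bd$ and $S_n(g,\cdot)=S_n(0,\cdot)$ for $n=1,2$, then $g=0$.
\end{lemma}
\begin{proof}
The map $g$ has fixed points with traces $0$ and $d$. The traces of $Dg^2$ at these points are $-2\Jac g$ and $d^2-2\Jac g$. Both lie in $\{0,d^2\}$, so $\Jac g=0$. After a shift we may assume that $a_0=0$.

Now $g$ does not depend on $y$. Its first coordinate is a monic polynomial $q(x)$ of degree $d$, of the kind considered in Lemma~\ref{one_root_lemma}, and the traces at the fixed points of $g$ are the multipliers of $q$. Thus $q$ has $d$ distinct fixed points. One of them, say $w$, has multiplier $0$, and the others have multiplier $d$. The polynomial $(x-w)q'(x)-d(q(x)-w)$ has degree less than $d$ and vanishes at all these points, so it is zero. Hence $q(x)=w+(x-w)^d$. Since $q$ is centered, $w=0$. Lemma~\ref{one_root_lemma} now gives $g=0$.
\end{proof}

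\section{Proofs of the main results}\label{proofs_sec}

Here we assume Theorem~\ref{growth_theorem} and the two lemmas below. The first lemma is the counterpart of the theorem on roots of multipliers in~\cite{FG}. For automorphisms it is due to Cantat and Dujardin~\cite{CD0}, and we include a short proof in Section~\ref{averaging_sec}.

\begin{lemma}\label{majority_lemma}
For every $f\in\cH_\bd$ and $\varepsilon>0$,
$$
\lim_{n\to\infty}d^{-n}\,\#\Bigl\{z\in\Sad_n:\ \Bigl|\frac1n\log|\rho_n(z)|-\chi(f)\Bigr|<\varepsilon\Bigr\}=1.
$$
\end{lemma}

\begin{lemma}\label{local_lemma}
Let $\bd$ and $\bd'$ be multidegrees with the same product $d$. Let $\Gamma_0$ be an irreducible analytic germ at $(0,0)\in\oH_\bd\times\oH_{\bd'}$, of dimension at least $N=\dim\oH_\bd$. Suppose that for every $n$ the identity $S_n(f,\cdot)=S_n(g,\cdot)$ holds for $(f,g)\in\Gamma_0$. Then $\Gamma_0$ is the germ of the graph of a standard isomorphism.
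\end{lemma}

\begin{proof}[Proof of Theorem~\ref{proportion_theorem} and Theorem~\ref{thmA}]
There are finitely many multidegrees with product $d$. Fix one of them. By Lemma~\ref{polynomial_lemma}, the set $V\subset\cH_\bd$ of maps satisfying (a) is Zariski closed in $\cH_\bd$.

The trace at a saddle differs from the unstable multiplier by less than $1$. So if $f\in V$ and $\varepsilon>0$, Lemma~\ref{majority_lemma} shows that all but $o(d^n)$ elements $u\in U_n$ satisfy
\begin{equation}\label{most_u}
\Bigl|\frac1n\log|u|-\chi(f)\Bigr|<\varepsilon.
\end{equation}
Since $\limsup d^{-n}\#U_n>0$, any two maps in $V$ satisfy~\eqref{most_u} with a common $n$ and $u$. As $\varepsilon$ is arbitrary, $\chi$ is constant on $V$. By Theorem~\ref{growth_theorem}, the set $V$ is bounded in $\oH_\bd$. A bounded constructible subset of $\C^N$ is finite.

For (b), let $V$ be the set of $f\in\cH_\bd$ such that, for every $n$, the multiset $U_n$ is contained in the list of roots of
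$$
T^{d^n}S_n\bigl(f,\,T+(\Jac f)^n/T\bigr)=\prod_{z\in\Fix(f^n)}\det\bigl(T-Df^n(z)\bigr).
$$
This set is Zariski closed and contains all maps satisfying (b). We may assume that the elements of $U_n$ have moduli greater than $1$, so none of them is the stable multiplier of a saddle. Then~\eqref{most_u} holds as before, and $V$ is finite.

Isospectral maps have the same dynamical degree $d=\deg_TS_1$. Hence Theorem~\ref{thmA} follows from (a), with $U_n$ the full list of traces.
\end{proof}

The same argument shows that isospectral automorphisms have equal Lyapunov exponents, even if their multidegrees differ.

\begin{proof}[Proof of Corollary~\ref{stable_corollary}]
The continuations of a point of $A_n$ form a finite covering of $\Lambda$, which is a connected component of the algebraic set $\{(\lambda,z):f_\lambda^n(z)=z\}$. On this component the function $1/\rho_n$ is holomorphic and bounded, hence constant. Thus every $f_\lambda$ satisfies condition (b) of Theorem~\ref{proportion_theorem}, where $U_n$ lists the unstable multipliers of the points of $A_n$. By the previous proof, the image of $\Lambda$ in $\cH_\bd$ is finite. It is connected, so it is a point.
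\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\bd'$ be a multidegree with product $d$. The isospectral pairs form a Zariski closed subset of $\cH_\bd\times\cH_{\bd'}$. Let $\Gamma$ be an irreducible component of it whose projection to $\cH_\bd$ is dominant.

Choose $(f_\nu,g_\nu)\in\Gamma$ with $f_\nu\to0$. The numbers $\chi(g_\nu)=\chi(f_\nu)$ are bounded by the upper estimate in Theorem~\ref{growth_theorem}. The lower estimate then shows that the sequence $g_\nu$ is bounded. By Lemmas~\ref{polynomial_lemma} and~\ref{origin_lemma}, its only limit point is $0$. Hence the closure $\overline\Gamma$ contains $(0,0)$. Lemma~\ref{local_lemma} applies to any local branch of $\overline\Gamma$ at this point. Since $\overline\Gamma$ is irreducible, it is the graph of a standard isomorphism. In particular, $\Gamma$ consists of pairs of conjugate maps.

The remaining components, taken over all $\bd'$, are finite in number and project into a proper Zariski closed subset of $\cH_\bd$. The complement of this subset has the required property.
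\end{proof}

By the Noetherian property, isospectrality in degree $d$ is defined by finitely many periods. So finitely many periods suffice in Theorems~\ref{thmA} and~\ref{thmB}, although the proof gives no bound on their number.

\section{Averaging over periodic orbits}\label{averaging_sec}

This section contains the proofs of Lemmas~\ref{majority_lemma} and~\ref{local_lemma}.

\subsection{Roots of the unstable multipliers}

\begin{proof}[Proof of Lemma~\ref{majority_lemma}]
The numbers $\chi_n(z)=\frac1n\log|\rho_n(z)|$ are uniformly bounded. Fix $\delta>0$, and let $B_n\subset\Sad_n$ be the invariant set on which $\chi_n>\chi(f)+\delta$.

Suppose that $\#B_n\ge cd^n$ along a subsequence, with $c>0$. By (F3), every limit of the uniform probability measures on these sets is invariant and bounded by $\mu/c$. By ergodicity it equals $\mu$. For every $l$, the mean of $\chi_n$ over $B_n$ is at most the mean of $\frac1l\log\|Df^l\|$. Letting $n\to\infty$ and taking the infimum over $l$, we get $\chi(f)+\delta\le\chi(f)$, which is absurd.

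Thus $\#B_n=o(d^n)$ for every $\delta>0$. By (F3), we have $\#\Sad_n\sim d^n$, and the mean of $\chi_n$ over $\Sad_n$ tends to $\chi(f)$. It follows that only $o(d^n)$ points satisfy $\chi_n\le\chi(f)-\varepsilon$.
\end{proof}

\subsection{Derivatives of the traces as Birkhoff sums}

From now on $n\ge2$. Let $\Omega_n$ be the group of roots of unity of order dividing $d^n-1$. Its elements play the role of itineraries. For $f=0$, the fixed points of $f^n$ correspond to the zero sequence and to the sequences $x_i=\zeta^{-D_i}$, $\zeta\in\Omega_n$. All of them are simple, so they move holomorphically with $f$. Let $\tau_{n,\zeta}$ be the germ at $0\in\oH_\bd$ of the trace at the point labelled by $\zeta$. Then $\tau_{n,\zeta}(0)=d^n$.

A \emph{frequency} is a positive element $m$ of $\Z[1/d]$, and its \emph{class} is the set $md^\Z$. The Birkhoff sum
$$
\eta_{n,m}(\zeta)=\sum_{l=0}^{n-1}\zeta^{md^l},\qquad\zeta\in\Omega_n,
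$$
depends only on the class of $m$. With the multidegree $\bd$ we associate the set of frequencies $F=\bigcup_{i\in\Z}F_i$, where
$$
F_i=\{2D_i,3D_i,\dots,d_iD_i\}\cup\{D_{i+1}-D_{i-1}\}.
$$
We call the last element \emph{exceptional}. Since
\begin{equation}\label{exceptional}
D_{i+1}-D_i<D_{i+1}-D_{i-1}<D_{i+1},\qquad D_{i+1}-D_{i-1}\ge\tfrac34D_{i+1},
\end{equation}
it is not an integer multiple of $D_i$, and $F_i\subset[\frac32D_i,D_{i+1}]$. The sets $F_i$ are therefore disjoint. As $F_{i+k}=dF_i$, the set $\mathcal F=F/d^\Z$ has exactly $N$ elements. We use it to index the following linear coordinates on $\oH_\bd$:
$$
t_{jD_i}=-\frac j{d_i}\,c_{i,j},\qquad t_{D_{i+1}-D_{i-1}}=-\Bigl(1-\frac1{d_{i-1}d_i}\Bigr)a_i.
$$
By~\eqref{rotation}, the rotation by $\xi$ multiplies $t_m$ by $\xi^m$.

\begin{proposition}\label{derivative_prop}
For every $n\ge2$ and $\zeta\in\Omega_n$,
$$
d^{-n}\tau_{n,\zeta}=1+\sum_{m\in\mathcal F}\eta_{n,m}(\zeta)\,t_m+O(|f|^2).
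$$
\end{proposition}
\begin{proof}
In the coordinates $\log x_i$, the differential of the $i$-th step of~\eqref{recurrence} is the matrix $\left(\begin{smallmatrix}A_i&B_i\\1&0\end{smallmatrix}\right)$, where
$$
B_i=\frac{a_ix_{i-1}}{x_{i+1}},\qquad
A_i=\frac{x_ip_i'(x_i)}{x_{i+1}}=d_i-d_iB_i-\sum_{j=2}^{d_i}jc_{i,j}\frac{x_i^{d_i-j}}{x_{i+1}}.
$$
Up to terms of order at least two in the $B_i$, the trace of the product of these $kn\ge2$ matrices equals
$$
\Bigl(\prod_iA_i\Bigr)\Bigl(1+\sum_i\frac{B_i}{A_{i-1}A_i}\Bigr),\qquad i\in\Z/kn\Z.
$$
Substitute $x_i=\zeta^{-D_i}+O(|f|)$ in the formula for $B_i$ and in the last expression for $A_i$. Grouping the indices $i$ modulo $k$ gives the result.
\end{proof}

\subsection{Averages of the Birkhoff sums}

The mean of $\zeta^m$ over $\Omega_n$ is $1$ if $m\equiv0$ modulo $d^n-1$, and is $0$ otherwise. So the moments of the sums $\eta_{n,m}$ count solutions of congruences. For large $n$ these come from exact equations.

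\begin{proposition}\label{congruence_prop}
Let $u,w$ be frequencies, and let $v$ be a frequency or zero. If $n$ is sufficiently large, then every congruence
$$
ud^{l_1}+vd^{l_2}\equiv wd^{l_3}\pmod{d^n-1}
$$
becomes an equality after the exponents are changed by suitable multiples of $n$.
\end{proposition}
\begin{proof}
We may assume that $u,v,w$ are integers. Three points of $\Z/n\Z$ leave a gap of length at least $n/3$. So, after adding a common integer to the exponents and reducing them modulo $n$, we may assume that they lie in $[0,2n/3]$. For large $n$ both sides then lie strictly between $0$ and $d^n-1$.
\end{proof}

Let $\cO$ be the ring generated by all roots of unity.

\begin{proposition}\label{moments_prop}
Let $\mathcal M$ be a finite set of frequencies from pairwise distinct classes.
\begin{enumerate}
\item[(i)] For large $n$ and $m,m'\in\mathcal M$, the mean of $\eta_{n,m}\overline{\eta_{n,m'}}$ over $\Omega_n$ equals $n$ if $m=m'$, and $0$ otherwise.
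\item[(ii)] Let $b_m\in\C$. If the function $\psi_n=\sum_{m\in\mathcal M}b_m\eta_{n,m}$ takes values in $\cO$ for all large $n$, then every $b_m$ lies in $\cO$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $q_n=(d^n-1)/(d-1)$. Apply Proposition~\ref{congruence_prop}, with $v=0$, to the frequencies $(d-1)m$. It shows that for large $n$ the numbers $md^l$, where $m\in\mathcal M$ and $0\le l<n$, are pairwise distinct modulo $q_n$. They are then also distinct modulo $d^n-1$, which gives (i).

For (ii), Fourier inversion on the group of $q_n$-th roots of unity gives
$$
q_nb_m=\sum_{\zeta^{q_n}=1}\zeta^{-m}\psi_n(\zeta)\in\cO
$$
for all large $n$. Since $q_{n+1}-dq_n=1$, we obtain $b_m\in\cO$.
\end{proof}

\subsection{Recovering the multidegree}

Let $\bd'$ be a second multidegree with product $d$. We mark the objects associated with it by primes.

\begin{proposition}\label{multidegree_prop}
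Let $E_0>0$ and $E_i=E_0D_i$. Suppose that for every $i\in\Z$:
\begin{enumerate}
\item[(i)] $jE_i\in F'$ for $1\le j\le d_i$;
\item[(ii)] $E_i-E_{i^*}\in F'$ for some index $i^*\le i-2$.
\end{enumerate}
Then there is $s\in\Z$ such that $E_i=D'_{i+s}$ and $i^*=i-2$ for all $i$.
\end{proposition}
\begin{proof}
We first show that no $E_i$ is exceptional. Suppose that $E_i=D'_{l+1}-D'_{l-1}$. By~\eqref{exceptional},
$$
E_i>E_i-E_{i^*}\ge\tfrac34E_i\ge\tfrac9{16}D'_{l+1}>D'_l.
$$
So $E_i-E_{i^*}$ is a multiple of $D'_l$ lying strictly between $D'_l$ and $D'_{l+1}$. This forces $d'_l\ge3$.

Next, $2E_i$ lies in $F'$ and in the interval $(D'_{l+1},2D'_{l+1})$. Hence it is the exceptional element of $F'_{l+1}$, and $d'_{l+1}=2$. If $d_i=2$, the previous paragraph applied to $E_{i+1}=2E_i$ gives $d'_{l+1}\ge3$, a contradiction. If $d_i\ge3$, then $3E_i\in F'$. But $3E_i$ lies in $[\frac98D'_{l+2},\frac32D'_{l+2})$, which contains no element of $F'$. So no $E_i$ is exceptional.

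Now suppose that $[E_{i-1},E_i)$ contains a term of the sequence $(D'_l)$, and let $D'_l$ be the largest such term. Then $E_i\in F'_l$, so $E_i$ is a multiple of $D'_l$ and is at least $2D'_l$. Since $0<E_{i^*}<D'_l$, the number $E_i-E_{i^*}$ lies in $F'_l$ and is not a multiple of $D'_l$. It is therefore equal to $D'_{l+1}-D'_{l-1}$. By~\eqref{exceptional},
\begin{equation}\label{two_steps}
E_i=D'_{l+1},\qquad E_{i^*}=D'_{l-1}.
\end{equation}
In particular, our supposition holds for $i+1$ as well. It holds for arbitrarily negative values of $i$, hence for all $i$. So every $E_i$ is a term of $(D'_l)$. Finally, $E_{i^*}\le E_{i-2}<E_{i-1}<E_i$ and~\eqref{two_steps} give $E_{i-1}=D'_l$ and $i^*=i-2$.
\end{proof}

\subsection{Isospectral germs}

\begin{proof}[Proof of Lemma~\ref{local_lemma}]
\emph{Step 1: the germ is a graph.} The local ring of $\Gamma_0$ is an integral domain, over which both $S_n(f,\cdot)$ and $S_n(g,\cdot)$ split into linear factors. Comparing the roots that do not vanish at the origin, we find permutations $\sigma_n$ of $\Omega_n$ with
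\begin{equation}\label{matching}
\tau_{n,\zeta}(f)=\tau'_{n,\sigma_n\zeta}(g)\quad\text{on }\Gamma_0.
\end{equation}
By Propositions~\ref{derivative_prop} and~\ref{moments_prop}(i), for large $n$ the maps $(\tau_{n,\zeta})_{\zeta\in\Omega_n}$ and $(\tau'_{n,\zeta})_{\zeta\in\Omega_n}$ are immersions at $0$. Applying a local left inverse of the second one to~\eqref{matching}, we get $g=\Phi(f)$ on $\Gamma_0$, where $\Phi$ is a holomorphic germ with $\Phi(0)=0$. Since $\dim\Gamma_0\ge N$, the germ $\Gamma_0$ is the whole graph of $\Phi$.

Write the linear part of $\Phi$ as $t'_{m'}=\sum_{m\in\mathcal F}b_{m,m'}t_m$. Differentiating~\eqref{matching} gives
\begin{equation}\label{linear_matching}
\eta_{n,m}(\zeta)=\sum_{m'\in\mathcal F'}b_{m,m'}\,\eta_{n,m'}(\sigma_n\zeta)
\end{equation}
for all $m\in\mathcal F$, $n\ge2$ and $\zeta\in\Omega_n$.

\emph{Step 2: each row of $(b_{m,m'})$ has one nonzero entry.} Means over $\Omega_n$ are not affected by $\sigma_n$. So Proposition~\ref{moments_prop}(i) shows that the rows $(b_{m,m'})_{m'\in\mathcal F'}$ are orthonormal. The left side of~\eqref{linear_matching} takes values in $\cO$, so $b_{m,m'}\in\cO$ by Proposition~\ref{moments_prop}(ii).

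Automorphisms of a cyclotomic field commute with complex conjugation. Hence the relation $\sum_{m'}|b_{m,m'}|^2=1$ holds for every Galois conjugate of the row, and all conjugates of its entries have modulus at most $1$. The norm of a nonzero algebraic integer has modulus at least $1$, so every nonzero entry has modulus $1$. Thus there are an injective map $\pi\colon\mathcal F\to\mathcal F'$ and numbers $b_m\in\cO$ of modulus $1$ such that
\begin{equation}\label{monomial}
\eta_{n,m}(\zeta)=b_m\,\eta_{n,\pi(m)}(\sigma_n\zeta).
\end{equation}

\emph{Step 3: the frequencies that are not exceptional.} Let $p$ be a prime, and suppose that $m$ and $pm$ both lie in $F$. For any frequency $u$ we have $\eta_{n,u}^p\equiv\eta_{n,pu}$ modulo $p\cO$. Together with~\eqref{monomial}, this shows that
$$
\frac1p\bigl(b_m^p\,\eta_{n,p\pi(m)}-b_{pm}\,\eta_{n,\pi(pm)}\bigr)
$$
takes values in $\cO$. If the classes $p\pi(m)$ and $\pi(pm)$ were different, Proposition~\ref{moments_prop}(ii) would give $b_{pm}/p\in\cO$. Multiplying by $\overline{b_{pm}}$, we would get $1/p\in\cO$, which is false. Hence $\pi(pm)=p\pi(m)$.

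For $1\le j\le d_i$, one can pass from $D_i$ to $jD_i$ within $F$ by multiplying by one prime at a time. Choose $E_0$ in the class $\pi(1)$, and put $E_i=E_0D_i$. It follows that $\pi(jD_i)$ is the class of $jE_i$, for all $i$ and $1\le j\le d_i$.

\emph{Step 4: the exceptional frequencies.} Let $u=D_i-D_{i-2}$, $v=D_{i-2}$ and $w=D_i$. Since $u+v=w$, the mean of $\eta_{n,u}\eta_{n,v}\overline{\eta_{n,w}}$ is positive for every $n$. By~\eqref{monomial}, the mean of $\eta_{n,\pi(u)}\eta_{n,\pi(v)}\overline{\eta_{n,\pi(w)}}$ is nonzero. Proposition~\ref{congruence_prop} then shows that the class $\pi(u)$ contains a number of the form $E_i-d^lE_{i-2}$. We can write it as $E_i-E_{i^*}$, with $i^*<i$.

If $i^*=i-1$, then $\pi(u)=\pi((d_{i-1}-1)D_{i-1})$. This contradicts the injectivity of $\pi$, because $u$ is exceptional and $(d_{i-1}-1)D_{i-1}$ is not. Hence $i^*\le i-2$, and Proposition~\ref{multidegree_prop} applies. We get $d'_{i+s}=d_i$ for all $i$. Since $\bd$ and $\bd'$ have the same product, $\bd'$ is a cyclic permutation of $\bd$. Moreover, $\pi$ is multiplication by $D'_s$ on all of $\mathcal F$.

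\emph{Step 5: conclusion.} After composing $\Phi$ with a shift, we may assume that $\bd'=\bd$ and that $\pi$ is the identity. Put $\zeta=1$ and $\xi=\sigma_2(1)$ in~\eqref{monomial}, with $n=2$. We get $2=b_m(\xi^m+\xi^{dm})$, so $b_m=\xi^{-m}=\xi^{-dm}$. The case $m=1$ shows that $\xi^{d-1}=1$. After composing $\Phi$ with the rotation by $\xi$, we may assume that $D\Phi(0)$ is the identity.

By~\eqref{matching}, composition with $\Phi$ permutes the germs $\tau_{n,\zeta}$, $\zeta\in\Omega_n$. For large $n$ these germs define an embedding, so $\Phi$ has finite order. A germ of finite order that is tangent to the identity is the identity. Thus the original $\Phi$ is a standard isomorphism.
\end{proof}

\section{Growth of the Lyapunov exponent at infinity}\label{growth_sec}

It remains to prove Theorem~\ref{growth_theorem}. We give each variable $x_i$ its own scale, so that the coefficients of~\eqref{recurrence} range over a compact set. When $f$ tends to infinity, a finite block of the rescaled equations decouples from the others. Lemma~\ref{one_root_lemma} will show that this block has at least two solutions, and this produces many large critical values.

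\subsection{Rescaling}

For a monic centered polynomial $P=z^e+\sum_{j\ge2}c_jz^{e-j}$, put $\|P\|=\max_j|c_j|^{1/j}$. Given $f\in\cH_\bd$, there is a unique positive $k$-periodic sequence $(r_i)$ with
\begin{equation}\label{radii}
r_i=\max\bigl\{\|p_i\|,\ r_{i+1}^{1/d_i},\ (|a_i|r_{i-1})^{1/d_i}\bigr\}.
\end{equation}
Indeed, in the variables $\log r_i$ the right side is a contraction for the maximum norm. In the variables $z_i=x_i/r_i$, the recurrence~\eqref{recurrence} reads
\begin{equation}\label{rescaled}
\alpha_iz_{i+1}=P_i(z_i)+\beta_iz_{i-1},
\end{equation}
where $P_i(z)=r_i^{-d_i}p_i(r_iz)$, $\alpha_i=r_{i+1}r_i^{-d_i}$ and $\beta_i=a_ir_{i-1}r_i^{-d_i}$. By~\eqref{radii},
\begin{equation}\label{normalized}
\max\{\|P_i\|,\alpha_i,|\beta_i|\}=1\quad\text{for every }i.
\end{equation}
Set $H=H(f)=\sum_{i=0}^{k-1}(d_i-1)\log r_i$. Then
\begin{equation}\label{products}
\alpha_0\cdots\alpha_{k-1}=e^{-H},\qquad|\beta_0\cdots\beta_{k-1}|=|\Jac f|\,e^{-H}.
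\end{equation}
Applying~\eqref{radii} to the smallest and to the largest $r_i$, we get $1\le r_i\le\max\{1,|f|\}$ for all $i$. It follows that $|c_{i,j}|$ and $|a_i|$ are at most $r_i^{d_i}$. Therefore
\begin{equation}\label{height}
\tfrac12\log^+|f|\le H\le N\log^+|f|.
\end{equation}

By~\eqref{normalized}, we have $|P_i(z)-z^{d_i}|\le|z|^{d_i}/12$ for $|z|\ge4$. So if a solution of~\eqref{rescaled} satisfies $|z_i|\ge\max\{4,|z_{i-1}|\}$, then
\begin{equation}\label{escape}
|\alpha_iz_{i+1}-z_i^{d_i}|\le\tfrac13|z_i|^{d_i},
\end{equation}
and consequently
\begin{equation}\label{escape_rate}
\alpha_i|z_{i+1}|\ge2|z_i|,\qquad |z_{i+1}/2|\ge|z_i/2|^{d_i}.
\end{equation}

\subsection{Critical values along a line}

Let $Z_i(z)$ be the solution of~\eqref{rescaled} with $Z_{-1}=0$ and $Z_0=z$. For $i\ge0$ it is a polynomial of degree $D_i$ whose leading coefficient is at least $1$. Starting from the first index at which $|Z_i(z)|\ge4$, the moduli $|Z_i(z)|$ increase. Hence~\eqref{escape} and~\eqref{escape_rate} hold for this solution whenever $|Z_i(z)|\ge4$. In particular, $|Z_i(z)|<4$ implies $|Z_j(z)|<4$ for $-1\le j\le i$.

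The next inequality is one half of the formula of Bedford and Smillie~\cite{BS5}, in the form that we need.

\begin{proposition}\label{critical_prop}
With critical points counted with multiplicities,
$$
\chi(f)\ge\log d+\limsup_{n\to\infty}\frac1{nd^n}\sum_{Z_{kn}'(c)=0}\log^+|Z_{kn}(c)|.
$$
\end{proposition}
\begin{proof}
Write $Z=Z_{kn}$, and let $A\ge1$ be its leading coefficient. Let $m_n=d^{-n}dd^c\log^+|Z|$. This is a probability measure on $\{|Z|=1\}$, and
$$\int\log|z-c|\,dm_n(z)=d^{-n}(\log^+|Z(c)|-\log A).$$
Since $Z'=d^nA\prod_c(z-c)$, we obtain
\begin{equation}\label{derivative_integral}
\int\log|Z'|\,dm_n=n\log d+d^{-n}\log A+d^{-n}\sum_c\log^+|Z(c)|.
\end{equation}

We work in the coordinates $(z_0,z_{-1})$ and regard $m_n$ as a measure on the line $L=\{z_{-1}=0\}$. Then $|Z'|\le\|Df^n\|$ on $L$. For $0\le j\le n$, the measures
$$
f^j_*m_n=dd^c\bigl(d^{j-n}\log^+|z_0\circ f^{n-j}|\bigr)\wedge d^{-j}[f^j(L)]
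$$
are supported in the bidisk of radius $4$. Along forward orbits of points in a compact set, \eqref{escape_rate} shows that $|z_{i-1}|\le\max\{R,|z_i|\}$ for a fixed $R$. So the potentials above converge locally uniformly to $G^+$ as $n-j\to\infty$. By (F1), $f^j_*m_n\to\mu$ when $j$ and $n-j$ both tend to infinity.

Fix $l$, and split $f^n$ into blocks of length $l$ and a bounded remainder. The chain rule gives
$$
\limsup_{n\to\infty}\frac1n\int\log\|Df^n\|\,dm_n\le\frac1l\int\log\|Df^l\|\,d\mu.
$$
Taking the infimum over $l$ and using~\eqref{derivative_integral} proves the proposition.
\end{proof}

\subsection{A decoupled block}

\begin{proof}[Proof of Theorem~\ref{growth_theorem}]
Let $(z_i)_{i\in\Z}$ be a bounded solution of~\eqref{rescaled}, and put $R=\sup|z_i|$. Then $|P_i(z_i)|\le2R$ for all $i$, which forces $R\le4$. On the support of $\mu$, the differential of the $i$-th step therefore has norm at most $C/\alpha_i$, where $C$ depends only on $\bd$. The upper bound follows from~\eqref{products} and~\eqref{height}.

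Put $\kappa=(d-1)/(kd^2)\le1/4$. By~\eqref{height}, the lower bound will follow if $\chi-\kappa H$ is bounded below on $\cH_\bd$. Suppose instead that
\begin{equation}\label{absurd}
\chi(f)-\kappa H(f)\to-\infty
\end{equation}
along a sequence of maps $f$. Then $H\to\infty$, and (F2) gives $\log|\Jac f|\le H/4$ far enough along the sequence. So both products in~\eqref{products} tend to zero. Passing to a subsequence, we may assume that $P_i,\alpha_i,\beta_i$ converge to limits $\hat P_i,\hat\alpha_i,\hat\beta_i$, and that $\alpha_t\le e^{-H/k}$ for a fixed index $t$.

\emph{Step 1: choice of the block.} Let $s$ be the largest index with $s\le t$ and $\hat\beta_s=0$. Let $e$ be the smallest index with $e\ge s$ and $\hat\alpha_e=0$. Then
$$s\le e\le t<s+k.$$
Translating all three indices by a multiple of $k$, we may assume that $0\le s<k$.

The recurrence~\eqref{rescaled} expresses $\alpha_ez_{e+1}$ as a polynomial $Q_f(z_s,z_{s-1})$. This only involves division by $\alpha_s,\dots,\alpha_{e-1}$, whose limits are nonzero. Since $\hat\beta_s=0$, the polynomials $Q_f$ converge to a polynomial $Q(z_s)$ in one variable, of the kind considered in Lemma~\ref{one_root_lemma}.

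If $s<e$, then $\hat\beta_e\ne0$ by the choice of $s$. If $s=e$, then $\|\hat P_s\|=1$ by~\eqref{normalized}. In both cases Lemma~\ref{one_root_lemma} shows that $Q$ has at least two distinct roots. The estimate~\eqref{escape}, applied to the limiting recurrence, places all roots of $Q$ in $\{|z|<4\}$.

Choose open disks $\Delta_1,\Delta_2$ around two distinct roots, with disjoint closures contained in $\{|z|<4\}$, and a number $0<c_0\le1$ such that $|Q|\ge2c_0$ on their boundaries. From now on, fix a map $f$ so far along the sequence that $c_0/\alpha_e\ge4$, that
$$|Q_f-Q|<c_0\quad\text{on the closed bidisk of radius }4,$$
and that the number
$$h=\log\frac{c_0}{2\alpha_t}\ge\frac Hk+\log\frac{c_0}2$$
is positive. The constant $c_0$ does not depend on this choice of $f$.

\emph{Step 2: counting critical values.} We use the following consequence of the Riemann--Hurwitz formula. Under a polynomial of degree $D$, the preimage of an open disk has $D-r$ components, where $r$ is the number of critical points in the preimage.

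Let $0\le l\le n-2$ and $i=s+lk$. The polynomial $Z_i$ has $D_i-1$ critical points, so $Z_i^{-1}(\Delta_1\cup\Delta_2)$ has at least $D_i+1$ components. Let $U$ be one of them. On $\overline U$ we have $|Z_i|<4$ and $|Z_{i-1}|<4$. Hence
$$
|\alpha_eZ_{e+lk+1}-Q\circ Z_i|<c_0\quad\text{on }\overline U.
$$
The function $Q\circ Z_i$ has a zero in $U$, and its modulus is at least $2c_0$ on $\partial U$. By Rouch\'e's theorem, $Z_{e+lk+1}$ has a zero in $U$. Its modulus on $\partial U$ is at least $c_0/\alpha_e\ge4$. Applying~\eqref{escape} and Rouch\'e's theorem repeatedly, we see that $Z_{kn}$ has a zero in $U$.

On $\partial U$ we also have $|Z_{t+lk+1}|\ge\max\{4,c_0/\alpha_t\}$. For $t=e$ this was just shown, and for $t>e$ it follows from~\eqref{escape_rate}. Since $t+lk+1\le i+k\le kn$, the second inequality in~\eqref{escape_rate} gives
$$
\log|Z_{kn}|\ge\frac{D_{kn}}{D_{i+k}}\,h=\frac{hd^{n-1}}{D_{s+lk}}=:y_l\quad\text{on }\partial U.
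$$
So every $U$ contains a component of $\{|Z_{kn}|<e^{y_l}\}$, and this set has at least $D_i+1$ components. It follows that at least $D_{s+lk}$ critical points $c$ of $Z_{kn}$ satisfy $\log|Z_{kn}(c)|\ge y_l$.

\emph{Step 3: summation.} The intervals $(y_l/d,y_l]$, for $0\le l\le n-2$, are disjoint. Therefore
\begin{align*}
\sum_c\log^+|Z_{kn}(c)|&=\int_0^\infty\#\{c:\log|Z_{kn}(c)|\ge y\}\,dy\\
&\ge\sum_{l=0}^{n-2}D_{s+lk}\Bigl(1-\frac1d\Bigr)y_l=(n-1)(d-1)d^{n-2}h.
\end{align*}
By Proposition~\ref{critical_prop},
$$
\chi(f)\ge\log d+\frac{d-1}{d^2}\,h\ge\kappa H(f)+\frac{d-1}{d^2}\log\frac{c_0}2.
$$
This holds for all maps far enough along the subsequence, which contradicts~\eqref{absurd}.
\end{proof}

\end{document}
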